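\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\hS}{\hat{\mathcal{S}}}
\newcommand{\FDP}{\mathrm{FDP}}
\newcommand{\TPP}{\mathrm{TPP}}
\newcommand{\FDR}{\mathrm{FDR}}
\newcommand{\TPR}{\mathrm{TPR}}
\newcommand{\fdp}{\mathrm{fdp}}
\newcommand{\tpp}{\mathrm{tpp}}
\newcommand{\lfdr}{\mathrm{lfdr}}
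\newcommand{\hl}{\widehat{\mathrm{lfdr}}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\amp}{\mathrm{amp}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\las}{\mathrm{L}}
\newcommand{\EB}{\mathrm{EB}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\soft}{soft}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{namedtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}

\title{Empirical Bayes Variable Selection at the Information Limit\\ in the AMP Framework}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For linear regression with an i.i.d.~Gaussian design, proportional dimensions and linear sparsity, \citet{HW} gave an empirical Bayes procedure whose tradeoff between false discoveries and power is optimal among rules based on a univariate function of the Lasso estimate. We remove the restriction on the competitors. We determine the best tradeoff curve available to \emph{any} selection rule, and attain it without knowledge of the distribution of the coefficients, the sparsity or the noise level. This holds for every coefficient distribution with finite variance, every sampling ratio, and all but countably many noise levels. The procedure comes with a stopping rule that controls the false discovery rate in finite samples, whatever the law of the response given the predictors, and loses no power in the limit. In particular, this answers a question of \citet{ALM}. The optimal procedure takes exponential time. A polynomial-time version attains at least the curve of Bayes-optimal approximate message passing, and at every parameter value it is strictly better than the Lasso oracle with the best regularization. Both results rest on a reduction that turns any estimator with prediction error at most $\tau^2$ into a selection rule as good as the local false discovery rate oracle in a normal means model with noise level $\tau$.
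\end{abstract}

\section{Introduction}
\label{sec:intro}

We study variable selection from data $(\bX,Y)$ generated by
\begin{equation}
\label{eq:model}
Y=\bX\beta+\zeta,\qquad \zeta\sim\calN_n(0,\sigma^2 I),
\end{equation}
with an $n\times p$ design $\bX$ and unknown $\beta\in\RR^p$ and $\sigma>0$. Write $\calH_0=\{i:\beta_i=0\}$ for the null variables and $\calS$ for the others. A selected set $\hS$ is judged by its false discovery proportion and its true positive proportion,
\[
\FDP(\hS)=\frac{|\hS\cap\calH_0|}{|\hS|\vee1},\qquad \TPP(\hS)=\frac{|\hS\cap\calS|}{|\calS|\vee 1},
\]
whose expectations are denoted $\FDR$ and $\TPR$. We ask which pairs $(\TPP,\FDP)$ can be achieved, and whether the best pairs can be achieved by someone who knows nothing about $\beta$ and $\sigma$.

For particular procedures, exact answers are available in the framework of approximate message passing (AMP), where $\bX$ has i.i.d.~Gaussian entries, $n/p\to\delta$, and the $\beta_i$ are drawn from a distribution $\Pi$ with an atom at zero. \citet{SBC} showed that false discoveries appear early along the Lasso path. \citet{WWM} showed that it is better to threshold a well tuned Lasso estimate $\hat\beta(\lambda)$. Most recently, \citet{HW} ranked the variables by an estimate of the local false discovery rate (lfdr) of $\hat\beta_i(\lambda)$. Their main theorem says that, for fixed $\lambda$ and under two regularity assumptions, this empirical Bayes (EB) ranking has the same limiting tradeoff as an oracle ranking, which is the best among statistics of the form $\varphi(\hat\beta_i(\lambda))$. They leave open a theory for data-dependent tuning, and the calibration of the threshold.

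A different line of work concerns the best of all procedures. When $\Pi$ and $\sigma$ are known, the natural ranking is by $P_i=\PP(\beta_i=0\mid\bX,Y)$. \citet{ALM} conjectured the limiting tradeoff of this ranking on the basis of a replica calculation; an earlier replica prediction for support recovery is in \citet{RG}. \citet{ALM} also asked whether optimal power is compatible with finite-sample FDR control, and proposed procedures that conjecturally achieve both when the prior is known. On the rigorous side, the limiting mutual information and mean squared error are known \citep{RP,BKMMZ}. \citet{CFLM} approximate the posterior means of Lipschitz functions of $\beta_i$ for a known, compactly supported prior, under a nondegeneracy condition. This covers $P_i$ when zero is an isolated point of the support. Posterior marginals are also studied by \citet{SS}, and estimation of $\Pi$ by \citet{FSWW}. We are not aware of an earlier procedure that is proved to reach the optimal tradeoff with an unknown prior, or to reach it under finite-sample FDR control.

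This paper gives a procedure that does both. Let $\fdp_\tau(\xi)$ be the smallest FDP at power $\xi$ in the normal means model where one observes $\Pi+\tau Z$. There are three noise levels,
\[
\tau_\opt\ \le\ \tau_\amp\ <\ \tau_\las ,
\]
of which the last bounds the performance of the oracle of \citet{HW} for every $\lambda$. Our main result, Theorem~\ref{thm:main}, has three parts. First, our procedure controls the FDR for all $n$ and $p$, even if the linear model is false. Second, a polynomial-time version has a curve at or below $\fdp_{\tau_\amp}$, and hence strictly below the curves of \citet{HW}, with no regularity assumption. Third, except at countably many $\sigma$, an exponential-time version has the curve $\fdp_{\tau_\opt}$, and no rule does better, even with knowledge of $\Pi$ and $\sigma$. The gain can be as large as possible: at a given FDP level, the optimal power can be close to one while the Lasso oracle has power close to zero.

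The main idea is to reduce selection to prediction. We remove a block of columns, predict $Y$ from the remaining columns by cross-fitting, and correlate the removed columns with the residuals. Conditionally, these correlations are exactly Gaussian, and their signal-to-noise ratio depends on the predictor only through its prediction error. No distributional theory or stability is needed for the predictor, so it can be tuned on the data in an arbitrarily discontinuous way. We then construct predictors that adapt to $\Pi$ and $\sigma$, and show that with the best predictor the reduction discards no information.

Section~\ref{sec:setup} fixes the setup and states the results we quote. Section~\ref{sec:procedure} defines the procedure, and Section~\ref{sec:theory} gives its analysis. Section~\ref{sec:example} measures the gain in an example, and Section~\ref{sec:lfdr} shows that our lfdr estimates recover the $P_i$. Section~\ref{sec:discussion} discusses limitations. All proofs are in the Appendix.

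\section{The asymptotic setup and earlier results}
\label{sec:setup}

The entries of $\bX$ are i.i.d.~$\calN(0,1/n)$, and $n/p\to\delta\in(0,\infty)$ as $p\to\infty$. The coefficients are i.i.d.~from
\[
\Pi=(1-\epsilon)\delta_0+\epsilon\Pi_1,\qquad \epsilon\in(0,1),\quad \PP(\Pi_1=0)=0,\quad \rho:=\EE\,\Pi^2<\infty,
\]
and $\bX,\beta,\zeta$ are independent. A distribution and a random variable drawn from it share a symbol. Throughout, $Z$ is an independent standard normal variable, with law $\gamma$ and density $\phi$. The rows of the data are $(x_j,y_j)$, the columns of $\bX$ are $X_i$, and $\|\cdot\|$ is the Euclidean or the operator norm.

Our benchmarks come from the two-groups model $T=\Pi/\theta+Z$ with noise level $\theta>0$; see \citet{SC}. Its marginal density and its lfdr are
\[
f_\theta(z)=\EE\,\phi(z-\Pi/\theta),\qquad \lfdr_\theta(z)=\frac{(1-\epsilon)\phi(z)}{f_\theta(z)} .
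\]
Let $\alpha_\theta(\xi)$ be the least type I error of a test of $\Pi=0$ that is based on $T$ and has power $\xi$. Put
\[
\fdp_\theta(\xi)=\frac{(1-\epsilon)\alpha_\theta(\xi)}{(1-\epsilon)\alpha_\theta(\xi)+\epsilon\xi},\qquad \fdp_\theta(0)=0 .
\]
By Lemma~\ref{lem:scalar}, $\fdp_\theta$ is an increasing bijection from $[0,1]$ to $[0,1-\epsilon]$, and $\fdp_\theta(\xi)$ is strictly increasing in $\theta$ for $0<\xi<1$. We write $\tpp_\theta$ for the inverse function, extended by $1$ on $[1-\epsilon,1]$.

We shall apply estimators to subsets of the rows and columns, so we allow small perturbations of the model. An \emph{admissible sequence} is a sequence of models \eqref{eq:model} with $k$ rows, $d$ columns, $\calN(0,1/n)$ design entries, coefficients i.i.d.~from $\Pi$ and noise level $s$, where $k/n\to1$, $d/p\to1$ and $s\to\sigma$. A \emph{learner} $\hat m$ maps a data set with $d$ columns to a vector in $\RR^d$. It has \emph{prediction error at most} $\tau^2$ if, along every admissible sequence,
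\[
\sigma^2+\|\hat m-\beta\|^2/n\ \le\ \tau^2+o_P(1).
\]
It has prediction error \emph{exactly} $\tau^2$ if the left side tends to $\tau^2$ in probability.

We quote three results. In the first two, the data come from an admissible sequence and have been multiplied by $\sqrt{n/k}$, so that the design entries have variance $1/k$. Let $\soft_a(x)=\sgn(x)(|x|-a)_+$.

\begin{namedtheorem}[Theorem 1.5 of \citealp{BM12}]
For $\lambda>0$, the Lasso estimator $\hat\beta(\lambda)$ has prediction error exactly $\tau(\lambda)^2$. Here $\tau=\tau(\lambda)$ satisfies, for a certain $a=a(\lambda)\ge0$,
\begin{equation}
\label{eq:lasso}
\tau^2=\sigma^2+\delta^{-1}\,\EE\big(\soft_{a\tau}(\Pi+\tau Z)-\Pi\big)^2 .
\end{equation}
\end{namedtheorem}

Put $\tau_\las=\inf_{\lambda>0}\tau(\lambda)$. The limits $\fdp^*(t;\lambda)$ and $\tpp^*(t;\lambda)$ that \citet{HW} obtain for their oracle and EB procedures are those of a test based on $\soft_{a\tau}(\Pi+\tau Z)$. This is in particular a test based on $\Pi/\tau(\lambda)+Z$, so
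\begin{equation}
\label{eq:HW}
\tpp^*(t;\lambda)=\xi\quad\Longrightarrow\quad \fdp^*(t;\lambda)\ge\fdp_{\tau(\lambda)}(\xi)\ge\fdp_{\tau_\las}(\xi).
\end{equation}

Given Lipschitz functions $g_0,g_1,\dots$, applied coordinatewise, AMP starts from $m^0=0$ and $z^0=Y$ and iterates
\begin{equation}
\label{eq:amp}
m^{t+1}=g_t(m^t+\bX^\top z^t),\qquad z^{t+1}=Y-\bX m^{t+1}+\frac{z^t}{k}\sum_{i=1}^d g_t'\big((m^t+\bX^\top z^t)_i\big).
\end{equation}

\begin{namedtheorem}[Theorems 1 and 2 of \citealp{BM11}]
For fixed $t$, the iterate $m^t$ has prediction error exactly $\tau_t^2$, where $\tau_0^2=\sigma^2+\rho/\delta$ and $\tau_{t+1}^2=\sigma^2+\delta^{-1}\EE(g_t(\Pi+\tau_tZ)-\Pi)^2$.
\end{namedtheorem}

Let $\iota(r)$ be the mutual information between $\Pi$ and $\sqrt r\,\Pi+Z$, and let $\mmse(r)=\EE\Var(\Pi\mid\sqrt r\,\Pi+Z)$. Define
\[
\Gamma(v)=\sigma^2+\frac{\mmse(1/v)}{\delta},\qquad
\Psi(v;a,\sigma^2)=\frac{\iota(a/v)}{\delta}+\frac a2\Big(\log\frac v{\sigma^2}+\frac{\sigma^2}v-1\Big),
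\]
and let $\tau_\amp^2$ be the largest fixed point of $\Gamma$.

\begin{namedtheorem}[Theorem 1 of \citealp{BKMMZ}, for the linear model]
Suppose that $\Pi$ has bounded support with at least two points. In the model with $k$ rows, $d$ columns, $\calN(0,1/n)$ design entries and noise level $\sigma$, if $k/n\to a>0$ and $d/p\to1$, then
\begin{equation}
\label{eq:RS}
\frac1n I(\beta;Y\mid\bX)\ \longrightarrow\ \calI(a,\sigma^2):=\min_{v>0}\Psi(v;a,\sigma^2).
\end{equation}
\end{namedtheorem}

Up to scaling, this one-variable form of the limit is the one in \citet[Section 2.1]{CFLM}. We also use the I-MMSE identity of \citet{GSV}: for a square integrable vector $w$ and an independent standard Gaussian vector $Z'$, the function $r\mapsto I(w;\sqrt r\,w+Z')$ is concave, with derivative $\frac12\EE\|w-\EE[w\mid\sqrt r\,w+Z']\|^2$. In particular $\iota'=\mmse/2$, so
\begin{equation}
\label{eq:dPsi}
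\partial_v\Psi=\frac{a}{2v^2}\Big(v-\sigma^2-\frac{\mmse(a/v)}\delta\Big),
\end{equation}
and all minimizers in \eqref{eq:RS} lie in $[\sigma^2,\sigma^2+\rho/\delta]$.

\section{A cross-fitted empirical Bayes selection procedure}
\label{sec:procedure}

Let $p\ge2$ and fix a learner. Put $J=\lceil\log p\rceil$ and $b=\lfloor p/J\rfloor$. Split the columns into $J$ \emph{blocks} $B$ and the rows into $J$ \emph{folds} $F$, in both cases deterministically and as evenly as possible. Let $\hat m^{B,F}$ be the output of the learner after the columns in $B$ and the rows in $F$ have been deleted, and let
\[
r^{B,F}=Y_F-\bX_{F,-B}\,\hat m^{B,F}
\]
be its residual on $F$. Let $e^B\in\RR^n$ be the unit vector whose restriction to each fold $F$ is $\sqrt{|F|/n}\;r^{B,F}/\|r^{B,F}\|$; if a residual vanishes, use a fixed direction instead. Our statistics are
\begin{equation}
\label{eq:T}
T_i=\sqrt n\,X_i^\top e^B,\qquad i\in B .
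\end{equation}
Removing a column before fitting is the idea of the distilled conditional randomization test \citep{LKJR}, and removing rows is that of the holdout randomization test \citep{TVZRB}. The link between the power of such tests and prediction error was found by \citet{KR} for a single hypothesis, and by \citet{WJ} for particular estimators. Removing a whole block lets us control the joint law of the $T_i$ for an arbitrary learner.

Next we estimate the proportion of nulls. Let $U_i=\sum_{j\le n}\sgn(y_j)x_{ji}$, with $\sgn(0)=1$. Let $H=\sqrt{\frac12\log(n\wedge b)}$ and
\[
K(z)=\int_{-1}^1(1-|w|)\,e^{H^2w^2/2}\cos(Hwz)\,dw .
\]
Define $\hat\pi_B$ as $|B|^{-1}\sum_{i\in B}K(U_i)$, truncated to $[0,1]$. The kernel is the one used by \citet{Jin} for normal means. We apply it to the $U_i$ because it then remains conservative, up to an explicit error, for every law of the response.

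With $h=b^{-1/5}$, our estimates of the marginal density and of the lfdr are
\[
\hat f_B(z)=\frac1{|B|h}\sum_{i\in B}\phi\Big(\frac{z-T_i}h\Big),\qquad
\hl_i=1\wedge\frac{\hat\pi_B\,\phi(T_i)}{\hat f_B(T_i)}\quad(i\in B).
\]
The \emph{EB selection path} is
\[
\hS^\EB(t)=\{i:\hl_i\le t\},\qquad 0\le t\le1 .
\]
To describe its tradeoff curve, we write $\FDP^\EB[\xi]$ for the FDP of the first set on the path whose TPP is at least $\xi$.

To calibrate the procedure we use the shape of the oracle's rejection regions. For every $\Pi$, the set $\{\lfdr_\theta\le t\}$ belongs to
\[
\calA=\big\{(-\infty,z_-]\cup[z_+,\infty):\ -\infty\le z_-\le z_+\le\infty\big\}.
\]
We therefore search over $\calA$ under a confidence envelope for the FDP, in the manner of \citet{GW}. Put
\[
\kappa=\Big[J\big(\sqrt{2\pi/b}+4Hb^{-1/4}\big)\Big]^{1/2},\qquad R_B(A)=\#\{i\in B:T_i\in A\},
\]
and note that $\kappa\to0$ in our asymptotic setup. Given a level $u$, choose in each block a region $A\in\calA$ that maximizes $R_B(A)$ subject to
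\begin{equation}
\label{eq:constraint}
|B|\big(\hat\pi_B\,\gamma(A)+\kappa\big)\le u\,R_B(A),
\end{equation}
and select the $i\in B$ with $T_i\in A$. If no region is feasible, select nothing from $B$. It suffices to try endpoints among the $T_i$ and $\pm\infty$, and ties are broken by a fixed rule. Let $\hS(u)$ be the union of the selections over the blocks. The \emph{calibrated procedure} at level $q\in(0,1)$ is
\[
\hS_q=\hS(q-\kappa).
\]

It remains to choose the learner. We use two. Given $k$ rows, each sets aside the last $\lceil\sqrt k\rceil$ rows and computes a list of candidates from the first $k_0=k-\lceil\sqrt k\rceil$. It returns the candidate with the smallest residual sum of squares on the rows set aside.

\begin{itemize}
\item \emph{The learner $\hat m^\amp$.} Consider the continuous piecewise linear functions with finitely many knots, rational knots and values at the knots, and constant tails. Enumerate the finite sequences $(g_0,\dots,g_t)$ of such functions in order of description length. The candidates are the outputs $m^{t+1}$ of \eqref{eq:amp}, run on the rescaled first $k_0$ rows, for the first $n$ sequences.
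\item \emph{The learner $\hat m^\opt$.} Enumerate the triples $(\Pi',\sigma',M)$ in which $\Pi'$ is finitely supported with rational atoms and weights, and $\sigma',M$ are positive rationals. A triple specifies a working model with noise level $\sigma'$ and coefficient vector $\beta'\one\{\|\beta'\|^2\le Md\}$, where the $\beta_i'$ are i.i.d.~from $\Pi'$. The candidates are those of $\hat m^\amp$, together with the posterior means under each of the first $n$ working models given the first $j$ rows, for all $j\le k_0$.
\end{itemize}

Neither learner uses $\Pi$ or $\sigma$. With $\hat m^\amp$, the whole procedure takes polynomially many arithmetic operations and evaluations of fixed univariate functions.

\section{Theoretical results}
\label{sec:theory}

We begin with validity, for which the linear model is not needed. As in \citet{CFJL}, call variable $i$ null if the response is independent of the $i$th predictor given the other predictors. Under \eqref{eq:model} with fixed $\beta$, this means $\beta_i=0$.

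\begin{theorem}
\label{thm:valid}
Let $n\ge1$ and $p\ge2$. Let the rows $(x_j,y_j)$ be i.i.d.~with $x_j\sim\calN_p(0,I/n)$ and with an arbitrary conditional law of $y_j\in\RR$ given $x_j$. For every learner,
\[
\PP\big(\FDP(\hS(u))\le u\text{ for all }u\in[0,1]\big)\ge1-\kappa .
\]
Consequently $\FDR(\hS_q)\le q$ and $\PP(\FDP(\hS_q)>q)\le\kappa$.
\end{theorem}

From now on we work in the setup of Section~\ref{sec:setup}. The next lemma says that each block behaves like a sample from a two-groups model.

\begin{lemma}
\label{lem:block}
Suppose that the learner has prediction error at most $\tau^2$. There are random variables $\theta_B\in[\sigma,\tau]$ such that, along every sequence of blocks,
\[
\sup_{A\in\calA}\Big|\frac{R_B(A)}{|B|}-\int_Af_{\theta_B}\Big|\to0,\qquad \sup_z|\hat f_B(z)-f_{\theta_B}(z)|\to0,\qquad \hat\pi_B\to1-\epsilon
\]
in probability. If the prediction error is exactly $\tau^2$, then also $\theta_B\to\tau$ in probability.
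\end{lemma}

This yields the reduction from selection to prediction.

\begin{theorem}
\label{thm:reduction}
Suppose that the learner has prediction error at most $\tau^2$. Then for all $\xi\in(0,1)$ and $q\in(0,1-\epsilon)$,
\[
\FDP^\EB[\xi]\le\fdp_\tau(\xi)+o_P(1),\qquad \TPP(\hS_q)\ge\tpp_\tau(q)-o_P(1).
\]
If the prediction error is exactly $\tau^2$, then $\FDP^\EB[\xi]\to\fdp_\tau(\xi)$ in probability.
\end{theorem}

By \eqref{eq:HW}, taking the Lasso as the learner already matches the oracle of \citet{HW}, without their two assumptions and with a calibrated threshold. To identify the best possible learner we exclude points of phase transition.

\begin{assumption}
\label{ass}
The function $\Psi(\cdot\,;1,\sigma^2)$ has a unique minimizer, denoted $\tau_\opt^2$.
\end{assumption}

For any $\Pi$ and $\delta$, this fails for at most countably many $\sigma$. Indeed, $\calI(1,\sigma^2)+\frac12\log\sigma^2$ is a minimum of affine functions of $\sigma^2$, and each minimizer $v$ gives a supergradient $1/(2v)$. By \eqref{eq:dPsi}, $\tau_\opt^2$ is a fixed point of $\Gamma$, so $\tau_\opt\le\tau_\amp$.

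\begin{proposition}
\label{prop:learners}
\begin{enumerate}
\item[(a)] Both $\hat m^\amp$ and $\hat m^\opt$ have prediction error at most $\tau_\amp^2$.
\item[(b)] Under Assumption~\ref{ass}, $\hat m^\opt$ has prediction error exactly $\tau_\opt^2$.
\item[(c)] For all $\Pi,\delta,\sigma$ we have $\tau_\amp<\tau_\las$.
\end{enumerate}
\end{proposition}

Parts (a) and (c) are close to known facts about adaptive AMP \citep{KRFU} and about convex penalties \citep{CM}, and we include their short proofs. Part (b) holds also when $\tau_\opt<\tau_\amp$, where AMP is suboptimal. The next theorem shows that $\tau_\opt$ is a barrier for selection by any method.

\begin{theorem}
\label{thm:converse}
Under Assumption~\ref{ass}, let $\hS$ be any sequence of selection rules based on $(\bX,Y)$. The rules may be randomized and may depend on $\Pi$ and $\sigma$. Then
\[
\FDP(\hS)\ge\fdp_{\tau_\opt}\big(\TPP(\hS)\big)-o_P(1).
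\]
\end{theorem}

Together these statements give our main result.

\begin{theorem}
\label{thm:main}
Fix $\Pi,\delta,\sigma$ as in Section~\ref{sec:setup}, $\xi\in(0,1)$ and $q\in(0,1-\epsilon)$.
\begin{enumerate}
\item[(a)] With either learner, $\FDR(\hS_q)\le q$ in finite samples, conditionally on $\beta$ and more generally in the setting of Theorem~\ref{thm:valid}.
\item[(b)] With either learner, and so in polynomial time,
\[
\FDP^\EB[\xi]\le\fdp_{\tau_\amp}(\xi)+o_P(1),\qquad\TPP(\hS_q)\ge\tpp_{\tau_\amp}(q)-o_P(1).
\]
Moreover $\fdp_{\tau_\amp}(\xi)<\fdp_{\tau_\las}(\xi)\le\fdp^*(t;\lambda)$ for all $(t,\lambda)$ with $\tpp^*(t;\lambda)=\xi$.
\item[(c)] Under Assumption~\ref{ass} and with the learner $\hat m^\opt$, in probability,
\[
\FDP^\EB[\xi]\to\fdp_{\tau_\opt}(\xi),\qquad\FDP(\hS_q)\to q,\qquad\TPP(\hS_q)\to\tpp_{\tau_\opt}(q).
\]
Every sequence of rules with $\FDP\le q+o_P(1)$ has $\TPP\le\tpp_{\tau_\opt}(q)+o_P(1)$. If $\tau_\amp=\tau_\opt$, the same limits hold with $\hat m^\amp$.
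\end{enumerate}
\end{theorem}

Part (c) compares $\hS_q$ with rules whose realized FDP is at most about $q$. A rule that is constrained only in expectation can sometimes gain by letting its FDP fluctuate; compare \citet{HR}. That problem can be solved too. Choose a distribution $\hat\nu$ on $[0,1]$ that maximizes $\int(1-u)|\hS(u)|\,d\hat\nu(u)$ subject to $\int u\,d\hat\nu(u)\le q-\kappa$. This is a finite linear program, because $|\hS(u)|$ is a right-continuous step function. Let $\hS_q^{\rm rand}=\hS(u)$ with $u$ drawn from $\hat\nu$, and let $\hS_q^{\rm rand}=\emptyset$ if $q\le\kappa$.

\begin{proposition}
\label{prop:rand}
Let $q\in(0,1)$. In the setting of Theorem~\ref{thm:valid}, $\FDR(\hS_q^{\rm rand})\le q$. Under Assumption~\ref{ass}, let $\overline{\tpp}$ be the least concave majorant of $\tpp_{\tau_\opt}$ on $[0,1]$. Every sequence of rules with $\FDR\le q$ has $\limsup\TPR\le\overline{\tpp}(q)$. With the learner $\hat m^\opt$, $\TPR(\hS_q^{\rm rand})\to\overline{\tpp}(q)$.
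\end{proposition}

Thus $\hS_q^{\rm rand}$ is optimal in the sense of \citet[Definition 1]{ALM}, with a gap that tends to zero, simultaneously for all $(\Pi,\sigma)$ that satisfy Assumption~\ref{ass}. This answers their question affirmatively.

\section{The size of the gain in an example}
\label{sec:example}

The strict inequality in Theorem~\ref{thm:main}(b) does not say how much is gained. A two-point prior shows that the gain can be large.

\begin{proposition}
\label{prop:example}
Let $\Pi_1=\delta_1$, and fix $\epsilon\in(0,1)$ and $q\in(0,1-\epsilon)$.
\begin{enumerate}
\item[(a)] There is an open interval of $\delta$ on which, as $\sigma\to0$, we have $\tpp_{\tau_\amp}(q)\to1$ while $\tpp_{\tau_\las}(q)$ stays bounded away from $1$.
\item[(b)] For every $\eta\in(0,1)$ there are $\delta,\sigma$ satisfying Assumption~\ref{ass} for which $\tpp_{\tau_\opt}(q)>1-\eta$ and $\tpp_{\tau_\las}(q)<\eta$.
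\end{enumerate}
\end{proposition}

\section{Estimating the posterior null probabilities}
\label{sec:lfdr}

An lfdr is also useful as a measure of the evidence about a single variable. The estimate of \citet[Section 6]{HW} targets the fraction of nulls among variables with a similar Lasso coefficient, and it has an upward asymptotic bias. Ours is consistent for the probability of being null given all of the data.

\begin{theorem}
\label{thm:lfdr}
Let $P_i=\PP(\beta_i=0\mid\bX,Y)$ be computed under the true $\Pi$ and $\sigma$. Under Assumption~\ref{ass}, for any learner with prediction error at most $\tau_\opt^2$,
\[
\frac1p\sum_{i=1}^p\EE\big(\hl_i-P_i\big)^2\to0 .
\]
Moreover, with $\tau=\tau_\opt$, the empirical distribution of the pairs $(\one\{\beta_i=0\},P_i)$ converges weakly in probability to the law of $(\one\{\Pi=0\},\lfdr_\tau(\Pi/\tau+Z))$.
\end{theorem}

The limiting lfdr has no atoms. Hence, for fixed $t\in(0,1)$, the FDP and TPP of $\{i:P_i\le t\}$ converge to those of the scalar test $\{\lfdr_\tau\le t\}$. Under Assumption~\ref{ass}, this proves the part of Conjecture 1 of \citet{ALM} that concerns a fixed threshold.

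\section{Discussion}
\label{sec:discussion}

Our power results are asymptotic, we prove no rates for them, and we report no simulations. The margin $\kappa$ was chosen to keep the proof short. It is of order $p^{-1/8}$ up to logarithms, so at realistic dimensions $\hS_q$ selects nothing, and a practical version would need a sharper envelope. The path $\hS^\EB$ and the estimates $\hl_i$ do not involve $\kappa$. Likewise, the enumerated lists of candidates are a theoretical device. Theorems~\ref{thm:valid} and~\ref{thm:reduction} allow any practical learner in their place.

When $\tau_\opt<\tau_\amp$ our optimal procedure takes exponential time, and we do not know whether this is necessary. The corresponding statement for estimation is a well known conjecture \citep{CM}. At the countably many $\sigma$ excluded by Assumption~\ref{ass}, parts (a) and (b) of Theorem~\ref{thm:main} still hold, but we do not identify the optimal curve. Finally, the independence of the Gaussian predictors is used throughout, and correlated designs would need new arguments.

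\begin{thebibliography}{99}
\small
\bibitem[Ahn et~al.(2022)]{ALM} T.~Ahn, L.~Lin and S.~Mei. Near-optimal multiple testing in Bayesian linear models with finite-sample FDR control. arXiv:2211.02778, 2022.
\bibitem[Barbier et~al.(2019)]{BKMMZ} J.~Barbier, F.~Krzakala, N.~Macris, L.~Miolane and L.~Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci.}, 116, 2019.
\bibitem[Bayati and Montanari(2011)]{BM11} M.~Bayati and A.~Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inform. Theory}, 57, 2011.
\bibitem[Bayati and Montanari(2012)]{BM12} M.~Bayati and A.~Montanari. The LASSO risk for Gaussian matrices. \emph{IEEE Trans. Inform. Theory}, 58, 2012.
\bibitem[Cand\`es et~al.(2018)]{CFJL} E.~Cand\`es, Y.~Fan, L.~Janson and J.~Lv. Panning for gold: model-X knockoffs for high dimensional controlled variable selection. \emph{J. R. Stat. Soc. B}, 80, 2018.
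\bibitem[Celentano et~al.(2023)]{CFLM} M.~Celentano, Z.~Fan, L.~Lin and S.~Mei. Mean-field variational inference with the TAP free energy: geometric and statistical properties in linear models. arXiv:2311.08442, 2023.
\bibitem[Celentano and Montanari(2022)]{CM} M.~Celentano and A.~Montanari. Fundamental barriers to high-dimensional regression with convex penalties. \emph{Ann. Statist.}, 50, 2022.
\bibitem[Fan et~al.(2026)]{FSWW} Z.~Fan, Y.~Shen, H.~Wang and Y.~Wu. Empirical Bayes linear regression in high dimensions: method of moments and sub-linear sample complexity. arXiv:2608.16771, 2026.
\bibitem[Genovese and Wasserman(2004)]{GW} C.~Genovese and L.~Wasserman. A stochastic process approach to false discovery control. \emph{Ann. Statist.}, 32, 2004.
\bibitem[Guo et~al.(2005)]{GSV} D.~Guo, S.~Shamai and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 51, 2005.
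\bibitem[Heller and Rosset(2021)]{HR} R.~Heller and S.~Rosset. Optimal control of false discovery criteria in the two-group model. \emph{J. R. Stat. Soc. B}, 83, 2021.
\bibitem[Hidmi and Weinstein(2026)]{HW} L.~Hidmi and A.~Weinstein. Empirical Bayes variable selection with Lasso statistics in the AMP framework. arXiv:2602.08486, 2026.
\bibitem[Jin(2008)]{Jin} J.~Jin. Proportion of non-zero normal means: universal oracle equivalences and uniformly consistent estimators. \emph{J. R. Stat. Soc. B}, 70, 2008.
\bibitem[Kamilov et~al.(2014)]{KRFU} U.~Kamilov, S.~Rangan, A.~Fletcher and M.~Unser. Approximate message passing with consistent parameter estimation and applications to sparse learning. \emph{IEEE Trans. Inform. Theory}, 60, 2014.
\bibitem[Katsevich and Ramdas(2022)]{KR} E.~Katsevich and A.~Ramdas. On the power of conditional independence testing under model-X. \emph{Electron. J. Stat.}, 16, 2022.
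\bibitem[Liu et~al.(2022)]{LKJR} M.~Liu, E.~Katsevich, L.~Janson and A.~Ramdas. Fast and powerful conditional randomization testing via distillation. \emph{Biometrika}, 109, 2022.
\bibitem[Massart(1990)]{Massart} P.~Massart. The tight constant in the Dvoretzky--Kiefer--Wolfowitz inequality. \emph{Ann. Probab.}, 18, 1990.
\bibitem[Reeves and Gastpar(2012)]{RG} G.~Reeves and M.~Gastpar. The sampling rate-distortion tradeoff for sparsity pattern recovery in compressed sensing. \emph{IEEE Trans. Inform. Theory}, 58, 2012.
\bibitem[Reeves and Pfister(2019)]{RP} G.~Reeves and H.~Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. \emph{IEEE Trans. Inform. Theory}, 65, 2019.
\bibitem[S\'aenz and Sur(2026)]{SS} M.~S\'aenz and P.~Sur. Characterizing finite-dimensional posterior marginals in high-dimensional GLMs via leave-one-out. arXiv:2601.00091, 2026.
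\bibitem[Su et~al.(2017)]{SBC} W.~Su, M.~Bogdan and E.~Cand\`es. False discoveries occur early on the Lasso path. \emph{Ann. Statist.}, 45, 2017.
\bibitem[Sun and Cai(2007)]{SC} W.~Sun and T.~T.~Cai. Oracle and adaptive compound decision rules for false discovery rate control. \emph{J. Amer. Statist. Assoc.}, 102, 2007.
\bibitem[Tansey et~al.(2022)]{TVZRB} W.~Tansey, V.~Veitch, H.~Zhang, R.~Rabadan and D.~Blei. The holdout randomization test for feature selection in black box models. \emph{J. Comput. Graph. Statist.}, 31, 2022.
\bibitem[Wang et~al.(2020)]{WWM} S.~Wang, H.~Weng and A.~Maleki. Which bridge estimator is the best for variable selection? \emph{Ann. Statist.}, 48, 2020.
\bibitem[Wang and Janson(2022)]{WJ} W.~Wang and L.~Janson. A high-dimensional power analysis of the conditional randomization test and knockoffs. \emph{Biometrika}, 109, 2022.
\bibitem[Yang and Barron(1999)]{YB} Y.~Yang and A.~Barron. Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.}, 27, 1999.
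\end{thebibliography}

\appendix
\section{Proofs}

We write $N_i=\one\{i\in\calH_0\}$. One averaging principle is used repeatedly. If uniformly integrable variables indexed by blocks, or by folds, tend to zero in probability along every sequence of indices, then their averages with deterministic weights tend to zero in mean. To see this, take the index with the largest absolute mean.

We first record the properties of the two-groups model. Put $G_\theta(t)=\EE\big(t-\lfdr_\theta(\Pi/\theta+Z)\big)_+$.

\begin{lemma}
\label{lem:scalar}
\begin{enumerate}
\item[(a)] The sets $\{\lfdr_\theta\le t\}$ belong to $\calA$, and $\lfdr_\theta$ takes each value at most twice.
\item[(b)] $\alpha_\theta$ is a continuous, strictly convex, increasing bijection of $[0,1]$, and $\fdp_\theta$ is a continuous increasing bijection from $[0,1]$ to $[0,1-\epsilon]$.
\item[(c)] For $t\in[0,1]$, $G_\theta(t)=\max_\xi\{t\epsilon\xi-(1-t)(1-\epsilon)\alpha_\theta(\xi)\}$. Each $\xi\in(0,1)$ attains this maximum for some $t\in(0,1)$, and the region $\{\lfdr_\theta\le t\}$ then has power $\xi$ and type I error $\alpha_\theta(\xi)$.
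\item[(d)] If $\theta<\theta'$ and $0<\xi<1$, then $\alpha_\theta(\xi)<\alpha_{\theta'}(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The likelihood ratio $L(z)=\EE\exp(z\Pi_1/\theta-\Pi_1^2/(2\theta^2))$ is finite, positive and strictly convex, and hence unbounded. Since $\lfdr_\theta=(1-\epsilon)/(1-\epsilon+\epsilon L)$, (a) follows.

By the Neyman--Pearson lemma the optimal regions are $\{L\ge c\}$. As $c$ runs over $(\inf L,\infty)$, their power and type I error decrease continuously and strictly from $1$ to $0$, and $\alpha_\theta'=1/c$ at the corresponding power. So $\alpha_\theta$ is strictly convex, and $\alpha_\theta(\xi)/\xi$ increases strictly from $0$ to $1$. This gives (b).

A test $\varphi$ with power $\xi$ and type I error $\alpha$ satisfies $\EE[(t-\lfdr_\theta(T))\varphi(T)]=t\epsilon\xi-(1-t)(1-\epsilon)\alpha$. The left side is maximized by $\varphi=\one\{\lfdr_\theta\le t\}$, which gives (c).

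For (d), note that $\Pi+\theta'Z$ can be simulated by adding Gaussian noise to $\Pi+\theta Z$. The optimal test at $\theta'$ is thus a randomized test at $\theta$ whose rejection probability lies in $(0,1)$ everywhere. By (a) and the necessity part of the Neyman--Pearson lemma, it is not optimal at $\theta$.
\end{proof}

\subsection{Finite-sample validity}

\begin{lemma}
\label{lem:pi}
In the setting of Theorem~\ref{thm:valid}, put $\mu_i=\EE U_i$ and
\[
\bar\pi_B=\frac1{|B|}\sum_{i\in B}\Big(\frac{\sin(H\mu_i/2)}{H\mu_i/2}\Big)^2,
\]
where $\sin(0)/0=1$. Then $|B\cap\calH_0|/|B|\le\bar\pi_B\le1$ and $\EE|\hat\pi_B-\bar\pi_B|\le4Hb^{-1/4}$.
\end{lemma}

\begin{proof}
Let $(x,y)$ be one row, with coordinates $x_i$, and let $\chi=\sgn(y)$. For bounded $g$, the function $\EE[g(y)\mid x]$ is unchanged by integrating out any one null coordinate. The coordinates are independent, so it is unchanged by integrating out all of them. Hence
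\begin{equation}
\label{eq:nullindep}
(x_i)_{i\in\calH_0}\ \text{ is independent of }\ \big(y,(x_i)_{i\notin\calH_0}\big).
\end{equation}
So $\mu_i=0$ for null $i$, which gives the first claim. As $\bar\pi_B\in[0,1]$, it suffices to prove the second claim for the untruncated average $\tilde\pi=|B|^{-1}\sum_{i\in B}K(U_i)$. We use the bounds $H^2\le n$, $e^{H^2}\le\sqrt b$ and $H\le b^{1/4}$.

\emph{Bias.} Fix $|t|\le H$. Put $r=t^2/n\le1$ and $a_i=e^{r/2}\,\EE[\chi\sin(tx_i)]$. Then $\EE e^{\mathrm it\chi x_i}=e^{-r/2}(1+\mathrm ia_i)$, so
\[
e^{t^2/2}\,\EE e^{\mathrm itU_i}=(1+\mathrm ia_i)^n .
\]
For an odd function $g$ the variables $g(x_i)$ are orthogonal, so Bessel's inequality gives $\sum_i(\EE[\chi g(x_i)])^2\le\EE g(x_1)^2$. Apply this to $g(x)=e^{r/2}\sin(tx)$ and to $g(x)=e^{r/2}\sin(tx)-tx$:
\[
\sum_ia_i^2\le\sinh r\le2r,\qquad\sum_i(a_i-t\mu_i/n)^2\le\sinh r-r\le r^3 .
\]
Since $na_i^2\le2t^2$,
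\[
|(1+\mathrm ia_i)^n-e^{\mathrm ina_i}|\le n(1+a_i^2)^{n/2}\,|1+\mathrm ia_i-e^{\mathrm ia_i}|\le ne^{t^2}a_i^2/2 .
\]
Together with the Cauchy--Schwarz inequality, these bounds give
\[
\frac1{|B|}\sum_{i\in B}\big|e^{t^2/2}\,\EE e^{\mathrm itU_i}-e^{\mathrm it\mu_i}\big|\le\frac{t^2e^{t^2}}b+n\sqrt{\frac{r^3}b}\le\frac{2H^2}{\sqrt b}\le2Hb^{-1/4}.
\]
Put $t=Hw$ and integrate against $(1-|w|)\,dw$ on $[-1,1]$. The result is $|\EE\tilde\pi-\bar\pi_B|\le2Hb^{-1/4}$.

\emph{Variance.} We have $|K'|\le He^{H^2/2}$, so $\tilde\pi$ is a Lipschitz function of $(U_i)_{i\in B}$ with constant $Hb^{-1/4}$. For $g\ge0$ we have $\EE g(\chi x)\le\EE g(x)+\EE g(-x)=2\,\EE g(x)$. With the Gaussian Poincar\'e inequality, this bounds the variance of $\tilde\pi$ given all rows but one by $2H^2b^{-1/2}/n$. The Efron--Stein inequality then gives $\Var\tilde\pi\le2H^2b^{-1/2}$. Finally, $2+\sqrt2\le4$.
\end{proof}

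\begin{proof}[Proof of Theorem~\ref{thm:valid}]
The unit vector $e^B$ is a function of $(\bX_{-B},Y)$. By \eqref{eq:nullindep}, the null $T_i$ in $B$ are therefore i.i.d.~standard normal. Let $V_B(A)$ count those that lie in $A$. By the inequality of \citet{Massart}, the Kolmogorov distance between an empirical distribution of $m$ points and its population has mean at most $\sqrt{\pi/(2m)}$. Hence
\begin{equation}
\label{eq:dkw}
\EE\sup_{A\in\calA}\frac{\big|V_B(A)-|B\cap\calH_0|\,\gamma(A)\big|}{|B|}\le\sqrt{2\pi/b}.
\end{equation}
With Lemma~\ref{lem:pi}, this shows that $D_B=\sup_{A\in\calA}(V_B(A)/|B|-\hat\pi_B\gamma(A))_+$ has mean at most $\kappa^2/J$. By Markov's inequality, with probability at least $1-\kappa$ we have $D_B\le\kappa$ for all $B$. On this event \eqref{eq:constraint} implies $V_B(A)\le uR_B(A)$, and summing over the blocks gives $\FDP(\hS(u))\le u$. If $q\le\kappa$ then $\hS_q$ is empty. Otherwise $\FDR(\hS_q)\le(q-\kappa)+\kappa$.
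\end{proof}

\subsection{From prediction to selection}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
Put $W=\bX_B\beta_B+\zeta$ and $s^2=\sigma^2+\|\beta_B\|^2/n$. Since $|B|/n\to0$, we have $s\to\sigma$ in probability. Given $\beta$, the vector $W$ is $\calN(0,s^2I)$ and independent of $\bX_{-B}$, and $Y=\bX_{-B}\beta_{-B}+W$. Let $\calG$ be generated by $(\beta,\bX_{-B},W)$, so that $e^B$ is $\calG$-measurable. By Gaussian conditioning, given $\calG$ the rows of $\bX_B$ are independent, and row $j$ has law $\calN(\beta_BW_j/(ns^2),\Sigma/n)$, where $\Sigma=I-\beta_B\beta_B^\top/(ns^2)$. Therefore
\begin{equation}
\label{eq:exact}
(T_i)_{i\in B}\mid\calG\ \sim\ \calN(c\beta_B,\Sigma),\qquad c=\sum_F\frac{|F|}n\,c_F,\qquad c_F=\frac{W_F^\top r^{B,F}}{s^2\sqrt{|F|}\,\|r^{B,F}\|}.
\end{equation}

\emph{The factor $c$.} Let $\ell_F=\|\hat m^{B,F}-\beta_{-B}\|^2/n$. Given $\beta$ and the rows outside $F$, the pair $(W_F,r^{B,F})$ is distributed as $(sZ',\,sZ'+\sqrt{\ell_F}\,Z'')$, where $Z',Z''$ are independent standard Gaussian vectors in $\RR^{|F|}$. The law of large numbers for $\|Z'\|^2$, $\|Z''\|^2$ and $Z'^\top Z''$ gives $c_F-(s^2+\ell_F)^{-1/2}\to0$ in probability, uniformly in $s\ge\sigma$ and $\ell_F\ge0$. Also $\EE c_F^2\le\sigma^{-2}$. By the averaging principle, $c-\bar c\to0$ in probability, where
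\[
\bar c=\sum_F\frac{|F|}n(s^2+\ell_F)^{-1/2}\in(0,1/\sigma].
\]
Given $\beta_B$, the data passed to the learner follow the linear model with $n-|F|$ rows, $p-|B|$ columns and noise level $s$. The hypothesis on the learner holds along all admissible sequences, and hence uniformly over $s$ in any shrinking neighborhood of $\sigma$. So $s^2+\ell_F\le\tau^2+o_P(1)$ along every sequence of folds, and averaging gives $\bar c\ge1/\tau-o_P(1)$. Define $\theta_B=\min(1/\bar c,\tau)$. Then $\theta_B\in[\sigma,\tau]$ and $c-1/\theta_B\to0$ in probability. If the prediction error is exactly $\tau^2$, the same argument gives $\theta_B\to\tau$.

\emph{The counts.} Write $(T_i)_{i\in B}=c\beta_B+\Sigma^{1/2}(Z_i)_{i\in B}$, where the $Z_i$ are i.i.d.~standard normal and independent of $\calG$. The matrix $I-\Sigma^{1/2}$ has rank and norm at most one, so
\[
\frac1{|B|}\sum_{i\in B}(T_i-\beta_i/\theta_B-Z_i)^2\to0\quad\text{in probability}.
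\]
The pairs $(\beta_i,Z_i)$ are i.i.d., and half-planes form a Glivenko--Cantelli class. Thus the empirical distribution function of the $\beta_i/\theta+Z_i$ converges to the distribution function of $f_\theta$, uniformly in its argument and in $\theta$. Since $f_\theta\le1$, the first claim follows.

\emph{The density estimate.} By \eqref{eq:exact} and the Poincar\'e inequality, $|B|^{-1}\sum_{i\in B}e^{\mathrm itT_i}$ has conditional variance at most $t^2/b$. Fourier inversion gives
\[
\EE\sup_z\big|\hat f_B(z)-\EE[\hat f_B(z)\mid\calG]\big|\le\frac1{2\pi\sqrt b}\int|t|e^{-h^2t^2/2}\,dt=\frac1{\pi h^2\sqrt b}\to0 .
\]
The conditional mean is the average of the $\calN(c\beta_i,\Sigma_{ii}+h^2)$ densities. We have $\max_i|\Sigma_{ii}-1|\le(s^2-\sigma^2)/\sigma^2$ and $|B|^{-1}\sum_{i\in B}|\beta_i|=O_P(1)$. So this average is uniformly within $o_P(1)$ of $|B|^{-1}\sum_{i\in B}\phi(z-\beta_i/\theta_B)$. The latter differs from $f_{\theta_B}(z)$ by at most $2\phi(0)$ times the Kolmogorov distance between $\Pi$ and the empirical distribution of $\beta_B$. This proves the second claim.

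\emph{The null proportion.} Apply Lemma~\ref{lem:pi} given $\beta$. Here $\mu_i=\beta_i\sqrt{2/\pi}\,(\sigma^2+\|\beta\|^2/n)^{-1/2}$. Since $H\to\infty$ and $\|\beta\|^2/n\to\rho/\delta$, the $i$th term of $\bar\pi_B$ differs from $N_i$ by $o(1)$ in mean. Hence $\hat\pi_B\to1-\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
\emph{The path.} The densities $f_\theta$, $\theta\in[\sigma,\tau]$, are tight and are uniformly bounded below on compact sets. So Lemma~\ref{lem:block} gives $|B|^{-1}\sum_{i\in B}|\hl_i-\lfdr_{\theta_B}(T_i)|\to0$ in probability. Let $A_{\theta,t}=\{\lfdr_\theta\le t\}$. By Lemma~\ref{lem:scalar}(a), $A_{\theta,t}\in\calA$, and $(\theta,t)\mapsto\int_{A_{\theta,t}}f_\theta$ is continuous, hence uniformly continuous on compact sets. It follows that $\hS^\EB(t)\cap B$ and $\{i\in B:T_i\in A_{\theta_B,t}\}$ differ in $o_P(|B|)$ elements, uniformly in $t$. Now use Lemma~\ref{lem:block} and \eqref{eq:dkw}, and average over the blocks. Uniformly in $t\in[0,1]$,
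\begin{equation}
\label{eq:counts}
\begin{aligned}
|\hS^\EB(t)|/p&=\sum_B\frac{|B|}p\int_{A_{\theta_B,t}}f_{\theta_B}+o_P(1),\\
V(t):=|\hS^\EB(t)\cap\calH_0|/p&=(1-\epsilon)\sum_B\frac{|B|}p\,\gamma(A_{\theta_B,t})+o_P(1).
\end{aligned}
\end{equation}
Let $\xi(t)=\TPP(\hS^\EB(t))$. By the first line and uniform continuity, $\xi(0)$ and the largest jump of $\xi(\cdot)$ are $o_P(1)$. So the first set on the path with TPP at least $\xi$ has TPP equal to $\xi+o_P(1)$.

By Lemma~\ref{lem:scalar}(c,d) we have $G_{\theta_B}\ge G_\tau$. Multiply the first line of \eqref{eq:counts} by $t$ and subtract the second. Since $|\calS|/p\to\epsilon$, we get, uniformly in $t$,
\[
t\epsilon\,\xi(t)-(1-t)V(t)\ge G_\tau(t)-o_P(1).
\]
As $G_\tau(t)\ge\epsilon-(1-t)$, this gives $\xi(t)\ge1-(1-t)/\epsilon-o_P(1)$. So the level $\xi<1$ is reached, with probability tending to one, before a fixed $t_1<1$. For $t\le t_1$, the last display and Lemma~\ref{lem:scalar}(c) give $V(t)\le(1-\epsilon)\alpha_\tau(\xi(t))+o_P(1)$ uniformly. This proves the bound on $\FDP^\EB[\xi]$. If the prediction error is exactly $\tau^2$, then \eqref{eq:counts} holds with $\tau$ in place of each $\theta_B$. In that case $V(t)=(1-\epsilon)\alpha_\tau(\xi(t))+o_P(1)$ uniformly, and the limit follows.

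\emph{The calibrated rule.} Let $u_p\to u\in(0,1-\epsilon)$ be deterministic, and fix $u'\in(0,u)$. For $\theta\in[\sigma,\tau]$, let $A_\theta\in\calA$ be the optimal region with power $\tpp_\theta(u')$. Then
\[
(1-\epsilon)\gamma(A_\theta)=u'\int_{A_\theta}f_\theta,\qquad\int_{A_\theta}f_\theta=\frac{\epsilon\,\tpp_\theta(u')}{1-u'}\ge\frac{\epsilon\,\tpp_\tau(u')}{1-u'}>0 .
\]
By Lemma~\ref{lem:block} and $\kappa\to0$, the region $A_{\theta_B}$ satisfies \eqref{eq:constraint} at level $u_p$ with probability tending to one. So the selected fraction of $B$ is at least $\epsilon\,\tpp_\tau(u')/(1-u')-o_P(1)$. Averaging over the blocks and letting $u'\uparrow u$, we obtain
\begin{equation}
\label{eq:power}
(1-u_p)\,|\hS(u_p)|/p\ge\epsilon\,\tpp_\tau(u)-o_P(1).
\end{equation}
By Theorem~\ref{thm:valid}, applied given $\beta$, the left side is at most $|\hS(u_p)\cap\calS|/p$ with probability at least $1-\kappa$. Take $u_p=q-\kappa$.
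\end{proof}

\subsection{The posterior distribution}

In this subsection Assumption~\ref{ass} holds and $\tau=\tau_\opt$. We derive what we need about the posterior from \eqref{eq:RS}, using only $\rho<\infty$. Adding one row at a time and applying a conditional central limit theorem is the approach of \citet{RP}. The following form of that limit theorem has the usual two-replica proof.

\begin{lemma}
\label{lem:clt}
Let $w$ be random vectors such that $\|w\|^2/n$ converges in $L^1$ to a constant, and let $\calF$ be $\sigma$-fields. Put $m=\EE[w\mid\calF]$, $C=\Cov(w\mid\calF)$ and $V=\tr C/n$, and suppose that $\|C\|/n\to0$ in probability. Then $\|w-m\|^2/n-V\to0$ in $L^1$. If $x\sim\calN(0,I/n)$ is independent of $(w,\calF)$, then for every $t$,
\[
\psi(t):=\EE\big[e^{\mathrm itx^\top(w-m)}\mid\calF,x\big]\quad\text{satisfies}\quad\EE\big|\psi(t)-e^{-t^2V/2}\big|^2\to0 .
\]
\end{lemma}

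\begin{proof}
The variables $\|C\|/n\le V\le\EE[\|w\|^2/n\mid\calF]$ are uniformly integrable, so $\EE\|C\|/n\to0$. We have $\|w-m\|^2=\|w\|^2-\|m\|^2-2m^\top(w-m)$, and
\[
\EE|m^\top(w-m)|/n\le(\EE\|C\|/n)^{1/2}(\EE\|m\|^2/n)^{1/2}\to0 .
\]
Subtracting the conditional mean from this identity gives the first claim. Let $w_1,w_2$ be conditionally independent copies of $w-m$. Then $\EE[(w_1^\top w_2/n)^2\mid\calF]=\tr C^2/n^2\le V\|C\|/n$, which tends to zero in probability. Hence
\begin{align*}
\EE[\psi(t)\mid\calF]&=\EE[e^{-t^2\|w_1\|^2/(2n)}\mid\calF]=e^{-t^2V/2}+o_P(1),\\
\EE[|\psi(t)|^2\mid\calF]&=\EE[e^{-t^2\|w_1-w_2\|^2/(2n)}\mid\calF]=e^{-t^2V}+o_P(1).
\end{align*}
Expanding the square gives the second claim.
\end{proof}

Fix sequences $d,s$ with $d/p\to1$ and $s\to\sigma$. Consider an infinite supply of rows $y_j=x_j^\top\beta+\zeta_j$, with $x_j\sim\calN_d(0,I/n)$ and noise level $s$. Let $\calD_k$ denote the first $k$ rows, and put
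\[
m_k=\EE[\beta\mid\calD_k],\quad C_k=\Cov(\beta\mid\calD_k),\quad V_k=\frac{\tr C_k}n,\quad\omega_k=\frac{\|C_k\|}n,\quad\ell_k=\frac{\|\beta-m_k\|^2}n .
\]
Let $\bar\zeta^{(k)}=\EE[(\zeta_1,\dots,\zeta_k)\mid\calD_k]$. The $V_k$ are uniformly integrable, and $\EE V_k\le d\rho/n=O(1)$.

\begin{proposition}
\label{prop:posterior}
If $k/n\to1$, then $\EE\omega_k\to0$, both $V_k$ and $\ell_k$ tend to $\tau^2-\sigma^2$ in $L^1$, and $\|\bar\zeta^{(k)}\|^2/n\to\sigma^4/\tau^2$ in probability.
\end{proposition}

\begin{proof}
Let $I_k=I_k(\Pi,s^2)$ be the mutual information between $\beta$ and the first $k$ responses, given the design.

\emph{Step 1: \eqref{eq:RS} holds whenever $\rho<\infty$.} Given $\eta\in(0,1)$, choose a nondegenerate truncation $\Pi'=\Pi\one\{|\Pi|\le M\}$ with $\EE(\Pi-\Pi')^2\le\eta^2$, and let $\beta'$ be the truncated vector. Split the noise into independent parts $\zeta'$ and $\zeta''$ with variances $(1-\eta)s^2$ and $\eta s^2$. The response is the sum of $\bX\beta'+\zeta'$ and $\bX(\beta-\beta')+\zeta''$. Data processing, subadditivity over parallel channels with independent noises, and the Gaussian capacity bound give
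\[
I_k(\Pi,s^2)\le I_k(\Pi',(1-\eta)s^2)+\frac{kd\eta}{2ns^2}.
\]
The same holds with $\Pi$ and $\Pi'$ interchanged. In the scalar channel the argument gives $\iota_\Pi(r)\le\iota_{\Pi'}(r/(1-\eta))+r\eta/2$, and the same with the roles interchanged. Both functions are $\rho/2$-Lipschitz, so $\iota_{\Pi'}\to\iota_\Pi$ locally uniformly as $\eta\to0$. The minimizers in \eqref{eq:RS} stay in a compact set, so letting $\eta\to0$ proves \eqref{eq:RS} for $\Pi$. Since $I_k$ is monotone in $s$ and $\calI$ is continuous, the limit is unchanged when the noise level is $s\to\sigma$.

\emph{Step 2: two derivatives.} The minimizer at $(1,\sigma^2)$ is unique. So, by the envelope theorem and \eqref{eq:dPsi}, $\calI$ has partial derivatives there:
\[
\partial_a\calI=\tfrac12\log(\tau^2/\sigma^2),\qquad\partial\calI/\partial(\sigma^{-2})=\tfrac12(\sigma^2-\sigma^4/\tau^2).
\]
Write $\mathsf h$ for differential entropy. The increment $I_{k+1}-I_k=\mathsf h(y_{k+1}\mid x_{k+1},\calD_k)-\frac12\log(2\pi es^2)$ is nonincreasing in $k$, because the rows are exchangeable and conditioning reduces entropy. Also $I_k$ is concave in $s^{-2}$, and by the I-MMSE identity its derivative is $\frac12(ks^2-\EE\|\bar\zeta^{(k)}\|^2)$. Derivatives of concave functions converge at a point where the limit is differentiable. So for every sequence with $k/n\to1$,
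\begin{equation}
\label{eq:two}
\mathsf h(y_{k+1}\mid x_{k+1},\calD_k)\to\tfrac12\log(2\pi e\tau^2),\qquad\EE(\bar\zeta^{(k)}_j)^2\to\sigma^4/\tau^2 .
\end{equation}
The second expectation does not depend on $j\le k$, by exchangeability.

\emph{Step 3: $\omega_k$ is small for most $k$.} Let $e$ be a $\calD_k$-measurable unit eigenvector of $C_k$ for its largest eigenvalue. Let $x=x_{k+1}$ and $Q=(e^\top x)(y_{k+1}-x^\top m_k)$. Since $Q$ is $\calD_{k+1}$-measurable,
\[
\EE[Q\,e^\top(m_{k+1}-m_k)]=\EE[Q\,e^\top(\beta-m_k)]=\EE\omega_k,\qquad\EE Q^2\le(s^2+3\,\EE V_k)/n .
\]
So $(\EE\omega_k)^2\le O(1)\,\EE\|m_{k+1}-m_k\|^2/n$. The $m_k$ form a martingale, whence $\sum_k(\EE\omega_k)^2=O(1)$. Call a sequence $k$ \emph{good} if $k/n\to1$ and $\EE\omega_k\to0$. Any windows of $\lceil\sqrt n\rceil$ consecutive indices located at $n+o(n)$ contain a good sequence.

\emph{Step 4: an upper bound for good $k$.} Let $g$ be the conditional density of $y_{k+1}-x_{k+1}^\top m_k$ given $(\calD_k,x_{k+1})$, and let $g_0$ be the $\calN(0,s^2+V_k)$ density. Lemma~\ref{lem:clt} with $w=\beta$ and Fourier inversion give
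\[
\EE\sup|g-g_0|\le\frac1{2\pi}\int\EE|\psi(t)-e^{-t^2V_k/2}|\,e^{-s^2t^2/2}\,dt\to0 .
\]
For large $p$ both densities are bounded by $1/\sigma$. The function $\Upsilon(x)=-x\log(\sigma x)$ is nonnegative and uniformly continuous on $[0,1/\sigma]$, and $\mathsf h(g)=\log\sigma+\int\Upsilon(g)$. Thus for every $M$,
\[
\EE\mathsf h(g)\ge\EE\mathsf h(g_0)-\EE\int_{|y|>M}\Upsilon(g_0(y))\,dy-o(1).
\]
The last integral is at most $O(1)+\frac12\log(1+V_k)$, and it tends to zero as $M\to\infty$ uniformly for bounded $V_k$. As $\EE V_k=O(1)$, its mean tends to zero uniformly in $p$. By \eqref{eq:two},
\begin{equation}
\label{eq:log}
\limsup\EE\log(s^2+V_k)\le\log\tau^2 .
\end{equation}

\emph{Step 5: concentration for good $k$.} Let $k<j\le k'$ with $k'/n\to1$, and put
\[
\tilde\zeta_j=\frac{s^2(y_j-x_j^\top m_k)}{s^2+V_k}.
\]
This variable is $\calD_{k'}$-measurable, and $\EE\zeta_j\tilde\zeta_j=\EE\tilde\zeta_j^2=\EE[s^4/(s^2+V_k)]$. Therefore
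\begin{equation}
\label{eq:pyth}
\EE\frac{s^4}{s^2+V_k}+\EE(\bar\zeta_j^{(k')}-\tilde\zeta_j)^2=\EE(\bar\zeta_j^{(k')})^2\to\frac{\sigma^4}{\tau^2}.
\end{equation}
Let $\Xi=\tau^2/(s^2+V_k)$. By \eqref{eq:pyth}, $\limsup\EE\Xi\le1$, and by \eqref{eq:log}, $\liminf\EE\log\Xi\ge0$. So the nonnegative variable $\Xi-1-\log\Xi$ has mean tending to zero, and $\Xi\to1$ in probability. Hence $V_k\to\tau^2-\sigma^2$ in $L^1$, and by Lemma~\ref{lem:clt} the same holds for $\ell_k$. It also follows that the second term in \eqref{eq:pyth} tends to zero.

\emph{Step 6: general $k$.} Choose good sequences $k_-\le k-2$ and $k_+\ge k$. Then
\[
\EE\|m_{k_+}-m_k\|^2/n=\EE V_k-\EE V_{k_+}\le\EE V_{k_-}-\EE V_{k_+}\to0 .
\]
So $\ell_k-\ell_{k_+}\to0$ in $L^1$, which gives the limits of $\ell_k$ and of $V_k=\EE[\ell_k\mid\calD_k]$. The identity $C_k=\EE[C_{k_+}\mid\calD_k]+\Cov(m_{k_+}\mid\calD_k)$ gives $\EE\omega_k\to0$.

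Finally, apply Step 5 to the pair $(k_-,k)$ with $j=k-1$ and $j=k$. Given $(\beta,\calD_{k_-})$, the two residuals $y_j-x_j^\top m_{k_-}$ are i.i.d.~$\calN(0,s^2+\ell_{k_-})$. So $(\bar\zeta^{(k)}_{k-1},\bar\zeta^{(k)}_k)$ converges in law to a pair of independent $\calN(0,\sigma^4/\tau^2)$ variables. The coordinates of $\bar\zeta^{(k)}$ are exchangeable, and their absolute moments are bounded by those of $\zeta_1$. Hence the variance of $\|\bar\zeta^{(k)}\|^2/n$ tends to zero.
\end{proof}

One consequence is that no learner predicts better than $\tau^2$. If $\hat m$ is $\calD_k$-measurable and $e$ is the unit vector in the direction of $m_k-\hat m$, then $\|\beta-\hat m\|^2\ge\|\beta-m_k\|^2-(e^\top(\beta-m_k))^2$. The last term has mean at most $n\,\EE\omega_k$. Therefore
\begin{equation}
\label{eq:nobetter}
\sigma^2+\|\hat m-\beta\|^2/n\ge\tau_\opt^2-o_P(1).
\end{equation}

The next lemma is a cavity computation. Expressing a posterior marginal through a leave-one-out likelihood ratio is a standard device; see, for example, \citet{SS}.

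\begin{lemma}
\label{lem:cavity}
In the model with $n$ rows, $d$ columns and noise level $\sigma$, where $d/p\to1$,
\[
\EE\Var(N_1\mid\bX,Y)\to v_*:=\EE\Var\big(\one\{\Pi=0\}\mid\Pi/\tau+Z\big).
\]
\end{lemma}

\begin{proof}
Let $\QQ$ be the law of the model given $\beta_1=0$, and work under $\QQ$. Then $\calF=(\bX_{-1},Y)$ follows the linear model with $d-1$ columns, and $X_1$ is independent of $(\calF,\zeta)$. The density of the law of $(\bX,Y)$ given $\beta_1=a$, with respect to its law under $\QQ$, is
\[
\Lambda(a)=\EE_\QQ\Big[\exp\Big(\frac{aX_1^\top\zeta}{\sigma^2}-\frac{a^2\|X_1\|^2}{2\sigma^2}\Big)\,\Big|\,\calF,X_1\Big].
\]
Let $\bar\zeta=\EE_\QQ[\zeta\mid\calF]$. Proposition~\ref{prop:posterior} gives $\|\bar\zeta\|^2/n\to\sigma^4/\tau^2$. The matrix $\Cov(\zeta\mid\calF)=\bX_{-1}C_n\bX_{-1}^\top$ has norm $o_P(n)$, since $\|\bX_{-1}\|=O_P(1)$. Its trace divided by $n$ tends to $V_0=\sigma^2-\sigma^4/\tau^2$. By Lemma~\ref{lem:clt} with $w=\zeta$, the conditional law of $X_1^\top(\zeta-\bar\zeta)$ given $(\calF,X_1)$ converges weakly in probability to $\calN(0,V_0)$. Truncating the exponential, we get
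\[
\EE_\QQ\big[e^{aX_1^\top(\zeta-\bar\zeta)/\sigma^2}\mid\calF,X_1\big]\ge e^{a^2V_0/(2\sigma^4)}-o_P(1).
\]
The variable $S=\sqrt n\,X_1^\top\bar\zeta/\|\bar\zeta\|$ is standard normal (use a fixed direction if $\bar\zeta=0$), and $\|X_1\|^2\to1$. Therefore
\[
\Lambda(a)\ge\Lambda_0(a)-o_P(1),\qquad\Lambda_0(a)=\exp\Big(\frac{aS}\tau-\frac{a^2}{2\tau^2}\Big).
\]
Both $\Lambda(a)$ and $\Lambda_0(a)$ have mean one, and the law of $\Lambda_0(a)$ does not depend on $p$. So $\EE_\QQ|\Lambda(a)-\Lambda_0(a)|=2\,\EE_\QQ(\Lambda_0(a)-\Lambda(a))_+\to0$. By bounded convergence in $a$, the variables $L=\int\Lambda\,d\Pi_1$ and $L_0=\int\Lambda_0\,d\Pi_1$ satisfy $\EE_\QQ|L-L_0|\to0$. By Bayes' formula,
\[
\EE\Var(N_1\mid\bX,Y)=\EE_\QQ\frac{\epsilon(1-\epsilon)L}{1-\epsilon+\epsilon L}.
\]
The integrand is Lipschitz in $L\ge0$, and the same expression with $L_0$ equals $v_*$.
\end{proof}

\subsection{The learners}

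\begin{proof}[Proof of Proposition~\ref{prop:learners}]
Fix an admissible sequence, and let $k_1=\lceil\sqrt k\rceil$. Given $\beta$ and the first $k_0$ rows, the validation error of a candidate $m$ is $s^2+\|m-\beta\|^2/n$ times a $\chi^2_{k_1}$ variable. There are $O(n^2)$ candidates. By a union bound, all of these $\chi^2$ variables are $k_1(1+o_P(1))$, uniformly. So the chosen candidate minimizes $s^2+\|m-\beta\|^2/n$ over the list up to a factor $1+o_P(1)$. It therefore suffices to exhibit a good candidate.

(a) The map $\Gamma$ is continuous, nondecreasing and bounded by $v_0=\sigma^2+\rho/\delta$. So the iterates $v_{t+1}=\Gamma(v_t)$ decrease to $\tau_\amp^2$. Our piecewise linear functions are dense in $L^2$ of any distribution on $\RR$, and for each of them $\EE(g(\Pi+\sqrt vZ)-\Pi)^2$ is continuous in $v$. By induction on $t$, the state evolution value $\tau_t^2$ can be made arbitrarily close to $v_t$ by a fixed choice of $g_0,\dots,g_{t-1}$. That choice is on the list for all large $n$, and the theorem of \citet{BM11} gives (a).

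(b) We use the chain rule for relative entropy, as in \citet{YB}. Fix a rational $M>\rho$. Let $P$ be the true law of $\calD_{k_0}$, and let $P'$ be its law under the working model $(\Pi',\sigma',M)$. Couple the coordinates of $\beta$ and $\beta'$ independently and optimally for the Wasserstein distance $W_2$, and put $\beta''=\beta'\one\{\|\beta'\|^2\le Md\}$. By convexity of relative entropy,
\[
\KL(P\,\|\,P')\le k_0\Big(\log\frac{\sigma'}s+\frac{s^2+\EE\|\beta-\beta''\|^2/n}{2\sigma'^2}-\frac12\Big).
\]
If $\EE\,\Pi'^2<M$, then $\beta''=\beta'$ with probability tending to one. As $\|\beta\|^2/d$ is uniformly integrable, $\limsup\EE\|\beta-\beta''\|^2/d\le W_2(\Pi,\Pi')^2$. Both $W_2(\Pi,\Pi')$ and $|\sigma'-\sigma|$ can be made arbitrarily small, and every triple is eventually on the list. So there is a deterministic sequence of listed triples, with this $M$ and with $\sigma'\le\sigma+1$, such that $\KL(P\,\|\,P')\le\eta_p^2n$, where $\eta_p\to0$ and $\eta_pn\to\infty$.

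Let $P_j$ and $P_j'$ be the conditional laws of $y_{j+1}$ given $(\calD_j,x_{j+1})$ in the two models. The chain rule gives $\sum_{j<k_0}\EE\,\KL(P_j\|P_j')\le\eta_p^2n$, with expectations under the true model. So some deterministic $j$ with $k_0-\lceil\eta_pn\rceil\le j<k_0$ has $\EE\,\KL(P_j\|P'_j)\le\eta_p$. Let $m_j'$ be the working posterior mean given $\calD_j$, which is a candidate. The means of $P_j$ and $P_j'$ are $x_{j+1}^\top m_j$ and $x_{j+1}^\top m_j'$. By the Cauchy--Schwarz inequality and the bound $\int(\sqrt{dP_j}-\sqrt{dP'_j})^2\le\KL(P_j\|P_j')$,
\[
|x_{j+1}^\top(m_j-m_j')|\le\KL(P_j\|P'_j)^{1/2}\Big(2\int y^2\,dP_j+2\int y^2\,dP_j'\Big)^{1/2}.
\]
The first integral has mean $s^2+d\rho/n$. The second has mean at most $\sigma'^2+Md/n$, because the working posterior is supported on the ball of radius $\sqrt{Md}$ and is independent of $x_{j+1}$. Taking expectations gives $\EE\|m_j-m_j'\|/\sqrt n=O(\sqrt{\eta_p})$. Since $j/n\to1$, Proposition~\ref{prop:posterior} shows that $\sigma^2+\|m_j'-\beta\|^2/n\to\tau_\opt^2$ in probability. This is the upper bound, and \eqref{eq:nobetter} is the lower bound.

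(c) Let $r(v)=\min_{a\in[0,\infty]}\EE(\soft_{a\sqrt v}(\Pi+\sqrt vZ)-\Pi)^2$, with $\soft_\infty=0$. The risk is jointly continuous in $(v,a)$, so the minimum is attained and $r$ is continuous. We have
\begin{equation}
\label{eq:strict}
r(v)>\mmse(1/v)\qquad\text{for all }v>0 .
\end{equation}
Indeed, the posterior mean is the unique optimal estimator and is strictly increasing, whereas soft thresholding with $a>0$ is constant on an interval. For $a=0$ the risk is $v$, which linear shrinkage improves to $\rho v/(\rho+v)$.

Next, the derivative of $\EE(\soft_a(\mu+Z)-\mu)^2$ in $\mu$ is $2\mu\,\PP(|\mu+Z|\le a)$. So $r(v)/v$ is nonincreasing, and so is $\Gamma_\las(v)/v$, where $\Gamma_\las=\sigma^2+r/\delta$. By \eqref{eq:strict}, $\Gamma_\las(\tau_\amp^2)>\tau_\amp^2$. By continuity and monotonicity there is $c>0$ such that $\Gamma_\las(v)>v$ for all $v\le\tau_\amp^2+c$. But \eqref{eq:lasso} gives $\Gamma_\las(\tau(\lambda)^2)\le\tau(\lambda)^2$ for every $\lambda$. Hence $\tau_\las^2\ge\tau_\amp^2+c$.
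\end{proof}

\subsection{Optimality}

In the next four proofs $\tau=\tau_\opt$.

\begin{proof}[Proof of Theorem~\ref{thm:lfdr}]
By \eqref{eq:nobetter}, the learner has prediction error exactly $\tau^2$. So \eqref{eq:counts} holds with $\tau$ in place of $\theta_B$. This says that the empirical distribution of $(N_i,\hl_i)$ converges weakly in probability to the law of $(\one\{\Pi=0\},\lfdr_\tau(\Pi/\tau+Z))$. In particular, $p^{-1}\sum_i\EE(N_i-\hl_i)^2\to v_*$. On the other hand,
\[
\frac1p\sum_i\EE(N_i-\hl_i)^2=\EE\Var(N_1\mid\bX,Y)+\frac1p\sum_i\EE(P_i-\hl_i)^2 ,
\]
and the first term on the right tends to $v_*$ by Lemma~\ref{lem:cavity}. This proves the first claim. The second claim follows, since a suitable learner exists by Proposition~\ref{prop:learners}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
We first show that the $N_i$ are almost uncorrelated under the posterior. Let $P_1'=\EE[N_1\mid\bX,Y,\beta_2]$. Subtracting $X_2\beta_2$ from $Y$ leaves the model with $p-1$ columns. So Lemma~\ref{lem:cavity} applies with $d=p$ and with $d=p-1$, and
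\[
\EE(P_1'-P_1)^2=\EE\Var(N_1\mid\bX,Y)-\EE\Var(N_1\mid\bX,Y,\beta_2)\to0 .
\]
Hence $\Cov(N_1,N_2\mid\bX,Y)=\EE[(P'_1-P_1)N_2\mid\bX,Y]$ tends to zero in $L^1$. Given the data, $\hS$ is independent of $\beta$. By exchangeability,
\[
\EE\Big(\frac1p\sum_{i\in\hS}(N_i-P_i)\Big)^2\le\frac1p+\EE|\Cov(N_1,N_2\mid\bX,Y)|\to0 .
\]
Let $V=|\hS\cap\calH_0|/p$ and $\xi=\TPP(\hS)$. For fixed $t\in(0,1)$, Theorem~\ref{thm:lfdr} now gives
\[
t\epsilon\xi-(1-t)V=\frac1p\sum_{i\in\hS}(t-P_i)+o_P(1)\le\frac1p\sum_{i=1}^p(t-P_i)_++o_P(1)=G_\tau(t)+o_P(1).
\]
Thus $V\ge(t\epsilon\xi-G_\tau(t))/(1-t)-o_P(1)$. By Lemma~\ref{lem:scalar}(c), these affine functions of $\xi$ include the tangents to $(1-\epsilon)\alpha_\tau$ at all interior points. Since $\alpha_\tau$ is continuous and convex on $[0,1]$, it is a uniform limit of maxima of finitely many such tangents. Therefore $V\ge(1-\epsilon)\alpha_\tau(\xi)-o_P(1)$. For any $\eta>0$, this gives the claim on the event $\xi\ge\eta$. On the complementary event, $\fdp_\tau(\xi)\le\fdp_\tau(\eta)$, which tends to zero with $\eta$.
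\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (a) is Theorem~\ref{thm:valid}. Part (b) follows from Theorem~\ref{thm:reduction}, Proposition~\ref{prop:learners}(a,c), Lemma~\ref{lem:scalar}(d) and \eqref{eq:HW}.

For (c), the learner has prediction error exactly $\tau^2$. For $\hat m^\opt$ this is Proposition~\ref{prop:learners}(b). For $\hat m^\amp$ with $\tau_\amp=\tau$, it follows from part (a) of that proposition and \eqref{eq:nobetter}. Theorem~\ref{thm:reduction} then gives the limit of $\FDP^\EB[\xi]$ and the bound $\TPP(\hS_q)\ge\tpp_\tau(q)-o_P(1)$. Theorem~\ref{thm:valid} gives $\FDP(\hS_q)\le q+o_P(1)$. Since $\tpp_\tau$ is nondecreasing and uniformly continuous, Theorem~\ref{thm:converse} implies that every rule satisfies
\begin{equation}
\label{eq:upper}
\TPP\le\tpp_\tau(\FDP)+o_P(1).
\end{equation}
This gives the optimality claim and the limit of $\TPP(\hS_q)$. The limit of $\FDP(\hS_q)$ then follows from Theorem~\ref{thm:converse}.
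\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rand}]
On the event in Theorem~\ref{thm:valid}, the mean of $\FDP(\hS(u))$ over $u\sim\hat\nu$ is at most $q-\kappa$. This gives $\FDR\le q$. The upper bound on $\TPR$ follows from \eqref{eq:upper} and Jensen's inequality, as $\overline{\tpp}$ is concave and nondecreasing.

Fix $\eta>0$. The function $\tpp_\tau$ is continuous, and it is constant on $[1-\epsilon,1]$. So there is a two-point distribution $\nu$ on $(0,1-\epsilon)$ with mean less than $q$ and $\int\tpp_\tau\,d\nu\ge\overline{\tpp}(q)-\eta$. It is feasible for large $p$, so \eqref{eq:power} gives
\[
\frac1p\int(1-u)|\hS(u)|\,d\hat\nu(u)\ge\epsilon\,(\overline{\tpp}(q)-\eta)-o_P(1).
\]
On the event in Theorem~\ref{thm:valid}, $(1-u)|\hS(u)|\le|\hS(u)\cap\calS|$ for all $u$. Hence $\liminf\TPR(\hS_q^{\rm rand})\ge\overline{\tpp}(q)-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
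For $0<\xi<1$ we have $\alpha_\theta(\xi)\to0$ as $\theta\to0$, and $\alpha_\theta(\xi)\to\xi$ as $\theta\to\infty$. So $\tpp_\theta(q)$ tends to $1$ and to $0$ in these two limits, and it is less than $1$ for every $\theta>0$.

(a) Rounding to the nearest atom shows that $\mmse(1/v)\le\PP(|Z|>1/(2\sqrt v))$. So $\mmse(1/v)/v$ vanishes as $v\to0$ and as $v\to\infty$, and it attains its maximum $\delta_-$ at some $v_1$. By \eqref{eq:strict}, $\delta_+=r(v_1)/v_1$ exceeds $\delta_-$. Let $\delta\in(\delta_-,\delta_+)$. The fixed point equation gives $\tau_\amp^2\le\sigma^2/(1-\delta_-/\delta)$, which tends to zero with $\sigma$. On the other hand $\Gamma_\las(v_1)>v_1$, so $\tau_\las^2\ge v_1$ for every $\sigma$.

(b) Choose $v_1$ with $\tpp_{\sqrt{v_1}}(q)<\eta$, and then $\delta\le\mmse(1/v_1)/v_1$. For every $\sigma$ we have $\Gamma(v_1)>v_1$, so $\tau_\las^2>\tau_\amp^2>v_1$. Since $\Pi$ has two atoms, $\iota\le\log2$, and
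\[
\tfrac12\big(\log(\tau_\opt^2/\sigma^2)-1\big)\le\Psi(\tau_\opt^2;1,\sigma^2)\le\Psi(\sigma^2;1,\sigma^2)\le(\log2)/\delta .
\]
Thus $\tau_\opt^2\le e\,4^{1/\delta}\sigma^2$. Take $\sigma$ small and outside the countable set where Assumption~\ref{ass} fails.
\end{proof}

\end{document}
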